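# Krein's uniqueness theorem for strings of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weyl matrix of $y^{(n)}=z\,y\,m$ determines the positive measure $m$, for every order $n\ge2$. The measure is arbitrary and the right endpoint may be singular. The same holds for every disconjugate expression in Pólya form with measure coefficients. Under a nondegeneracy condition involving no smoothness, the Weyl matrix determines all coefficients up to a Liouville transform. In particular, two spectra determine a cubic string with an arbitrary finite mass distribution. For $n=2$ we obtain a proof of Krein's uniqueness theorem that does not use de Branges' ordering theorem.

## 1. Introduction

### The problem and previous results

Weikard [18] shows that the Weyl–Titchmarsh matrix of a system $Ju'+qu=\lambda wu$ with measure coefficients is invariant under Liouville transforms. The inverse spectral problem asks for the converse.

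In order two the converse is well understood. Its prototype is Krein's theorem that the Weyl function of a string determines an arbitrary mass distribution [14, 7]. See [9, 10] for extensions. The proofs rest on de Branges' ordering theorem [5].

In higher dimension de Branges subspaces are not ordered, and the converse fails for general systems: the summands of a direct sum can be reparametrized independently. For scalar equations of order $n\ge3$, the results known to me are of two kinds.

* **Constant or smooth weight.** Uniqueness is due to Leibenzon [15] and Yurko [19]. Bondarenko [4] extended it to distributional lower-order coefficients. See also Andersson [1] for self-adjoint equations and Barcilon [2] for the beam.
* **Finitely many point masses.** Lundmark and Szmigielski [16] and Kohlenberg, Lundmark and Szmigielski [13] solved the discrete cubic string. Beals and Szmigielski [3] solved a discrete beam.

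Results of the first kind use precise high-energy asymptotics, and those of the second kind use finite algebraic recursions. Neither tool is available for a general measure, and I know of no earlier uniqueness theorem for general measures in any order $n\ge3$.

### Setting

Let $n\ge2$ and $0<b\le\infty$. A *string of order $n$* is a tuple $S=(w_1,\dots,w_{n-1};m)$ of locally finite positive Borel measures on $[0,b)$, where the $w_i$ have full support and no atoms. Its equation is
$$\frac{d}{dm}\frac{d}{dw_{n-1}}\cdots\frac{d}{dw_1}\,y=zy .$$
This means that $y=y_1$ and
$$dy_i=y_{i+1}\,dw_i\quad(1\le i<n),\qquad dy_n=z\,y_1\,dm, \tag{1.1}$$
with $y_n$ left-continuous.

Two strings are *equivalent* if an increasing homeomorphism of their intervals carries the measures of one to those of the other. In the normal form (1.1) the multiplier of a Liouville transform has been fixed, and this change of variable is what remains.

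Let $W(x,z)$ be the fundamental matrix with $W(0,z)=\mathbb 1$, and put $\phi_j=W_{1,n+1-j}$. For $0<L<b$ let $M^L(z)$ be the upper unitriangular matrix for which the solution $\sum_{i\le j}M^L_{ij}\phi_i$ satisfies
$$y_1(L)=\dots=y_{j-1}(L)=0 .$$
Up to indexing, this is the Weyl matrix of [19].

A *Weyl matrix of $S$* is any locally uniform limit $M$, on $\mathbb C\setminus\mathbb R$, of $M^L$ along a sequence $L\to b$. Such limits always exist (Proposition 4), and our results hold for every choice. The *Weyl solutions* are
$$\psi_j=\sum_{i\le j}M_{ij}\phi_i .$$
The string is *regular* if all its measures are finite. Then $M=M^b$ is unique and is determined by the monodromy matrix $W(b,z)$.

Define the *zero-energy curve* and the *optical length* by
$$\Gamma(x)=\big(\phi_1(x,0),\dots,\phi_{n-1}(x,0)\big),\qquad
\tau(x)=\int_{[0,x)}\Big(\frac{dw_1}{d\nu}\cdots\frac{dw_{n-1}}{d\nu}\frac{dm}{d\nu}\Big)^{1/n}d\nu,$$
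where $\nu=m+\sum w_i$. The curve does not depend on $m$, and its last coordinate is $w_1[0,x)$. The function $\tau$ is continuous.

### Results

**Theorem 1.** *Let $S$ and $\tilde S$ be strings of order $n$ with a common Weyl matrix.*

*(a) If $\Gamma(x)=\tilde\Gamma(\tilde x)$, then $\phi_j(x,z)=\tilde\phi_j(\tilde x,z)$ for all $j$ and $z$.*

*(b) If one of the two curves is contained in the other, then $S$ and $\tilde S$ are equivalent.*

*In particular, for given $w_1,\dots,w_{n-1}$, a Weyl matrix determines $m$.*

For $n=2$ the hypothesis of (b) always holds, and (b) is Krein's uniqueness theorem in full generality.

**Theorem 2.** *Suppose that the optical length of $S$ is strictly increasing. Then every string that shares a Weyl matrix with $S$ is equivalent to $S$.*

For the Euler–Bernoulli beam $(py'')''=zy\,m$ we have $w_1=w_3=dx$ and $w_2=dx/p$. So the Weyl matrix determines both $p$ and $m$ whenever $1/p$ is positive and locally integrable and the absolutely continuous part of $m$ has full support.

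**Theorem 3.** *Fix finite measures $w_1,\dots,w_{n-1}$. A finite measure $m$ with $m(\{0\})=0$ is determined by the $n-1$ functions $M_{k,k+1}$. It is also determined by the spectra, counted with multiplicity, of the $2n-2$ problems*
$$y_1(b)=\dots=y_k(b)=0,\qquad y_1(0)=\dots=y_{n-k-1}(0)=y_i(0)=0,$$
*where $1\le k<n$ and $i\in\{n-k,n-k+1\}$. If $w_j=w_{n-j}$ for all $j$, the problems with $k\le n/2$ suffice.*

For the cubic string $y'''=zy\,m$ on a finite interval, the two spectra for $y(0)=y'(0)=y(b)=0$ and $y(0)=y''(0)=y(b)=0$ therefore determine $m$.

**Scope.** Every real equation with continuous coefficients that is disconjugate on a compact interval takes the form (1.1) by Pólya's factorization [6]. Neither of our structural hypotheses can simply be omitted:

* For $y''+y=zy\,m$ on $[0,2\pi]$, which is not disconjugate, the measures $\delta_1$ and $\delta_{1+\pi}$ give the same monodromy matrix.
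* On an interval without mass, only finitely many functionals of the $w_i$ affect the Weyl matrix. So Theorem 2 needs a nondegeneracy condition when $n\ge3$.

For even $n$ and $w_j=w_{n-j}$, the system (1.1) has Weikard's form, with $J_{i,n+1-i}=(-1)^i$ and $\lambda=-z$. For a regular definite problem with periodic boundary conditions, his matrix is $\mathbb M=\frac12(\mathbb 1-W)^{-1}(\mathbb 1+W)J^{-1}$, where $W=W(b,z)$. It determines $W$, so Theorem 2 is the converse of [18, Theorem 6.2] for this class. We do not claim uniqueness from the smaller $\frac n2\times\frac n2$ Weyl function of a separated problem, and we do not characterize the possible data.

**Method.** We compare two strings through $g_j=\log(\psi_j/\tilde\psi_j)$ and apply Jensen's formula to the product $g_1\cdots g_n$ of these logarithms. Each factor grows at most like $|z|^{1/n}$. In Theorem 1(a) the product has $n$ zeros at the origin. It is not analytic across the real axis, but each of the $n-1$ couplings between consecutive Weyl solutions costs at most one zero (Lemma 7). This forces at least linear growth, which first-order asymptotics exclude.

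The positivity arguments of Section 2 follow Gantmacher and Krein [11]. The factorization (2.2) is modelled on Nikishin systems [17] and on the principle that a divisor has one point on each oval of a Harnack curve [12]. Working at a fixed $x$ is in the spirit of the coupling problem [8].

## 2. The structure of Weyl solutions

Put $\varepsilon_k=(-1)^{k-1}$ and $R_k=\{z\in\mathbb R:\varepsilon_kz<0\}$. Consecutive rays $R_k$ are opposite.

A *Herglotz function* is analytic in $\mathbb C_+$ with nonnegative imaginary part. A *Stieltjes function* has the form $s(\zeta)=c+\int_{[0,\infty)}(t+\zeta)^{-1}d\sigma(t)$ with $c\ge0$ and $\sigma\ge0$. Equivalently, $s$ is analytic off $(-\infty,0]$ and nonnegative on $(0,\infty)$, and $-s$ is Herglotz. For such a function $s(r)$ decreases, $rs(r)$ increases, and
$$\cos(\vartheta/2)\,s(r)\le|s(re^{i\vartheta})|\le s(r)/\cos(\vartheta/2),\qquad|\vartheta|<\pi. \tag{2.1}$$

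Let $W_{I,K}$ denote the minor with rows $I$ and columns $K$. Empty minors equal $1$. Put $F_k=\{1,\dots,k\}$ and $G_k=\{n-k+1,\dots,n\}$.

**Proposition 4.** *Every string has a Weyl matrix. Let $M$ be one, fix $0<x<b$, and write $\psi_j=\psi_j(x,\cdot)$.*

*(i) Column $k+1$ of $M$ is analytic off $\overline{R_k}$, and $|M_{ij}(re^{i\theta})|\le C(1+r)/|\sin\theta|$. The entry $M_{k,k+1}$ is a Herglotz function of $-\varepsilon_kz$. The function*
$$E_k=\psi_{k+1}-M_{k,k+1}\psi_k$$
*is analytic off $\overline{R_{k-1}}$, in particular across $R_k$.*

*(ii) There is a factorization*
$$\psi_j=s_{j-1}\,a_j/a_{j-1},\qquad1\le j\le n. \tag{2.2}$$
*Here $a_0=a_n=1$ and $s_0$ is a positive constant. For $1\le k<n$, $s_k$ is a Stieltjes function of $\varepsilon_kz$ with a finite positive limit at $0$, and*
$$a_k(z)=\prod_l(1+\varepsilon_kz/t_l).$$
*The $t_l$ are positive, and their counting function satisfies $N_k(r)\le Cr^{1/n}$.*

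*(iii) For $z\in R_j$,*
$$|\psi_j(z)|\le\frac{\max_I|W_{I,G_j}(x,z)|}{\min_IW_{I,G_{j-1}}(x,z)}.$$

**Proof.** *Step 1: minors.* For $k$-element sets, draw an arrow $I'\to I$ of *type $i$* if $I$ is obtained from $I'$ by replacing $i+1$ by $i$, with indices taken modulo $n$. For a fixed set of columns, the minors $X_I$ of a transfer matrix satisfy
$$dX_I=\sum_{I'\to I}X_{I'}\,d\omega_i,\qquad \omega_i=w_i\ (i<n),\quad\omega_n=\varepsilon_kz\,m, \tag{2.3}$$
where $i$ is the type of the arrow.

Hence every $k$-minor is a power series in $\varepsilon_kz$ with nonnegative coefficients. Over an interval of positive length, the constant term is positive if the row set is $F_k$ or the column set is $G_k$. Indeed, arrows of types $i<n$ lead from $G_k$ to every set, and from every set to $F_k$.

Suppose that the mass on the interval consists of $N$ interior atoms, and that $1\le k<n$. Then each $k$-minor has degree at most $N$. The degree equals $N$ when the row set is $F_k$, because a path of arrows can return to $F_k$ before and after each atom.

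Until Step 5, $\psi_j$ and $M$ refer to the boundary conditions at $L$. Put $\Delta_k=W_{F_k,G_k}(L)$. Let $D_j$ be the $j\times j$ determinant formed from row $1$ of $W(x)$ and rows $F_{j-1}$ of $W(L)$, in the columns $G_j$. Cramer's rule gives
$$\psi_j=\frac{D_j}{\Delta_{j-1}},\qquad B_{ik}:=(-1)^{k+1-i}M_{i,k+1}=\frac{W_{F_k,\,G_{k+1}\setminus\{n+1-i\}}(L)}{\Delta_k}. \tag{2.4}$$
If $T$ is the transfer matrix over $[x,L)$, the Cauchy–Binet formula gives
$$D_j=\sum_{I\not\ni1}T_{F_{j-1},I}\,W_{\{1\}\cup I,G_j}(x),\qquad
\Delta_{j-1}=\sum_IT_{F_{j-1},I}\,W_{I,G_{j-1}}(x). \tag{2.5}$$
On $R_j$ all $(j-1)$-minors are nonnegative, so (iii) follows.

The solution $E_k$ has the form $\phi_{k+1}+\sum_{i<k}c_i\phi_i$ and satisfies the first $k-1$ conditions at $L$. By Cramer's rule, its coefficients $c_i=M_{i,k+1}-M_{k,k+1}M_{ik}$ have poles only at zeros of $\Delta_{k-1}$.

In Steps 2–4 we assume that the $w_i$ have positive continuous densities and that $m$ consists of finitely many atoms $0<x_1<x_2<\cdots$.

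*Step 2: signs of residues.* Put $\zeta=\varepsilon_kz$ and write $B_{kk}=P_k/\Delta_k$. We claim that, in the variable $\zeta$, the zeros of $\Delta_k$ are negative and simple, and $P_k/\Delta_k$ has negative residues there.

Let $Q_k=W_{F_{k+1}\setminus\{k\},G_k}(L)$. By (2.3), $\partial_L\Delta_k=w_k'(L)\,Q_k$. The Desnanot–Jacobi identity for the submatrix with rows $F_{k+1}$ and columns $G_{k+1}$ shows that
$$P_kQ_k=\Delta_{k-1}\Delta_{k+1}>0\quad\text{at every zero of $\Delta_k$ in $R_k$.} \tag{2.6}$$

The claim is trivial for $L\le x_1$. Suppose that it holds for $L=x_N$. For $L$ slightly larger, the old zeros persist with negative residues. There is one new zero $\zeta(L)<0$, and it tends to $-\infty$ as $L\downarrow x_N$. Its velocity $-w_k'Q_k/\partial_\zeta\Delta_k$ is continuous and, by (2.6), nonzero. So the velocity is positive, and by (2.6) the new residue $P_k/\partial_\zeta\Delta_k$ is negative.

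On $(x_N,x_{N+1}]$ the degree of $\Delta_k$ is constant, so the claim is an open condition on $L$. It is also closed. At a limit point the zeros of $\Delta_k$ are negative, $P_k$ does not vanish at them by (2.6), and $P_k/\Delta_k$ is Herglotz. This proves the claim.

Since the $c_i$ are regular on $R_k$, we have $\operatorname{Res}B_{ik}=B_{i,k-1}\operatorname{Res}B_{kk}\le0$ for $i<k$. Thus, for $i\le k$, $B_{ik}$ is Herglotz in $\zeta$ and positive for $\zeta\ge0$. Hence $1/B_{ik}$ is a Stieltjes function of $\zeta$.

*Step 3: zeros of the Weyl solutions.* Assume that $x$ is not an atom and that, for every $k$, $\psi_k(x,\cdot)$ does not vanish at a zero of $\Delta_k$. These conditions hold for a dense set of $x$, since a nontrivial solution cannot vanish on an interval.

Let there be $N_-$ atoms in $(0,x)$ and $N_+$ atoms in $(x,L)$, and put $N=N_-+N_+$. By (2.5) and Step 1, $D_j(0)>0$ and the leading term of $D_j$ is a positive multiple of
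$$(\varepsilon_jz)^{N_-}(\varepsilon_{j-1}z)^{N_+}.$$
The first factor is omitted for $j=n$, and the second for $j=1$. Strict positivity comes from the term $I=\{2,\dots,j\}$. In particular, $\sum_j\deg D_j=(n-1)N$.

On $R_k$ consider
$$\psi_k\psi_{k+1}=\psi_kE_k+M_{k,k+1}\psi_k^2=\frac{D_kD_{k+1}}{\Delta_{k-1}\Delta_k}.$$
As a function of $\zeta$ it has $N$ simple poles there, all with positive residue. By the leading terms, it is positive as $\zeta\to-\infty$. So it has a zero between any two consecutive poles and another beyond the last pole.

Summing over $k$ accounts for $(n-1)N$ zeros of $D_1,\dots,D_n$. None is counted twice, since $R_{j-1}\cap R_j=\emptyset$. These are therefore all the zeros.

Let $a_k$ be the polynomial with $a_k(0)=1$ whose zeros are those of $D_k$ in $R_k$. Put $s_k=\psi_{k+1}a_k/a_{k+1}$. Then $s_0$ is constant. For $k\ge1$, $s_k(0)>0$ and the poles and zeros of $s_k$ alternate along $R_k$, starting with a pole. Hence $s_k$ is a Stieltjes function of $\zeta$.

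*Step 4: uniform bounds.* Fix $x<x'\le L$. The Cauchy–Binet formula at $x'$ shows that, for $\varepsilon_kz=1$, $B_{ik}$ is a weighted mean of the quotients
$$W_{I,G_{k+1}\setminus\{n+1-i\}}(x')\big/W_{I,G_k}(x').$$
With (2.1), this gives the bound in (i), uniformly in $L$. It also gives local bounds for column $k+1$ off $\overline{R_k}$.

In the same way, on $\overline{R_j}$ the function $\psi_j$ is a weighted mean of the quotients $D_j^I/W_{I,G_{j-1}}(x')$. Here $D_j^I$ is defined like $D_j$, using rows $I$ of $W(x')$. Expanding as in (2.5), the term indexed by $G_{j-1}$ shows that $D_j^I(0)>0$. Hence there are $\delta,C>0$, independent of $L$, such that
$$C^{-1}\le\psi_j(z)\le C\qquad(z\in\overline{R_j},\ |z|\le\delta).$$

It follows that $a_k$ has no zeros in $|z|\le\delta$ and that $s_k(0)\le C$. At the point $\varepsilon_kz=\delta$ we have $a_k\ge1\ge a_{k+1}>0$, so $s_k\ge C^{-1}$ there.

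Substituting $y_i=t^{i-1}\hat y_i$ with $t=1+|z|^{1/n}$, Gronwall's inequality gives $\|W(x,z)\|\le Ce^{C|z|^{1/n}}$. Now use $a_{k+1}=\psi_{k+1}a_k/s_k$, the bound on $M$, and (2.1). Induction gives $|a_k(ir)|\le Ce^{Cr^{1/n}}$. Since $|a_k(ir)|\ge2^{N_k(r)/2}$ and $N_k(\delta)=0$, we obtain $N_k(r)\le Cr^{1/n}$.

*Step 5: passage to the limit.* For a general string, approximate the distribution functions of the $w_i$ uniformly on $[0,L]$. Approximate $m$ weakly by interior atoms, separately on $[0,x)$, $[x,x')$ and $[x',L)$. The three transfer matrices converge locally uniformly in $z$, because their Taylor coefficients are integrals of continuous kernels against powers of $m$. For each approximant, move $x$ slightly so that Step 3 applies.

The constants of Step 4 are uniform along this approximation and independent of $L$. Montel's and Helly's theorems let us pass to limits along subsequences, first in the approximation and then as $L\to b$.

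The functions $E_k$ also converge across $R_k$. They are analytic there and locally bounded by $C/|\operatorname{Im}z|$. On a small disc centred on $R_k$, multiply by the quadratic vanishing at its two real boundary points and use the maximum principle. ∎

Define $\log\psi_j=\log s_{j-1}+\log a_j-\log a_{j-1}$, where $\log s_k$ and $\log a_k$ are real on $-R_k$. We have
$$\log a_k(z)=\zeta\int_0^\infty\frac{N_k(t)\,dt}{t(t+\zeta)},\qquad\zeta=\varepsilon_kz. \tag{2.7}$$
Together with (2.1), this gives
$$|\log\psi_j(re^{i\theta})|\le\frac{C(1+r^{1/n})}{|\sin\theta|},\qquad
|\psi_j(re^{i\theta})|\ge C^{-1}|\sin\theta|\quad\text{for small }r. \tag{2.8}$$
All these functions, including the logarithms, commute with complex conjugation.

## 3. First-order asymptotics

For nonreal $z$, let $\kappa_1(z),\dots,\kappa_n(z)$ be the $n$th roots of $z$ in order of decreasing real part. The first $k$ of them are $(\varepsilon_kz)^{1/n}e^{i\pi l/n}$ with $l=1-k,3-k,\dots,k-1$, where the root is principal. Hence
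$$\Lambda_k:=\kappa_1+\dots+\kappa_k=\gamma_k(\varepsilon_kz)^{1/n},\qquad\gamma_k=\frac{\sin(k\pi/n)}{\sin(\pi/n)}.$$
The boundary values on $R_k$ satisfy $\kappa_{k+1}=\overline{\kappa_k}$.

**Lemma 5.** *Let $0<x<b$. Every $k$-minor satisfies*
$$\log|W_{I,K}(x,z)|\le\tau(x)\operatorname{Re}\Lambda_k(z)+o(|z|^{1/n})$$
*as $z\to\infty$, uniformly in $\arg z$. Equality holds if $K=G_k$ and $\varepsilon_kz\to+\infty$.*

**Proof.** We may assume $1\le k<n$. Use $\nu$ as the independent variable, opening each atom of $m$ into an interval. Then (1.1) becomes an ordinary differential equation with densities $\beta_1,\dots,\beta_n\in[0,1]$, and $\tau=\int(\beta_1\cdots\beta_n)^{1/n}$.

Given $\eta>0$, there are positive step functions $c_i$ such that, with $c=(c_1\cdots c_n)^{1/n}$,
$$\Big|\int c-\tau(x)\Big|+\sum_i\int|c\beta_i/c_i-c|<\eta.$$
To see this, first take $c_i=\beta_i+\delta$ and let $\delta\to0$, using dominated convergence. Then approximate by step functions with values in $[\delta,1+\delta]$.

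Write $z=t^n\omega$ with $|\omega|=1$. On each step substitute $y_i=d_i\hat y_i$, where $d_1=1$ and $d_{i+1}/d_i=tc/c_i$. The coefficient matrix becomes $t(cZ+Y)$. Here $Z$ is the unitary cyclic shift with corner entry $\omega$, and $\int\|Y\|\le C\eta$.

The generator induced by $Z$ on $\bigwedge^k\mathbb C^n$ is normal, and the largest real part of its eigenvalues is $\operatorname{Re}\Lambda_k(\omega)$. The substitutions cost only a fixed power of $t$. Gronwall's inequality now gives the upper bound.

For the lower bound let $\varepsilon_kz=t^n$ and $X_I=t^{-\sum_{i\in I}i}\,W_{I,G_k}$. By (2.3),
$$X_I'=t\sum_{I'\to I}\beta_iX_{I'}.$$
The graph of arrows is strongly connected. Its adjacency matrix is the induced generator just considered, with $\omega=\varepsilon_k$, so its Perron root is $\gamma_k$. Let $l$ and $r$ be its left and right Perron vectors, with $\sum l_Ir_I=1$.

The weights $l_Ir_{I'}/\gamma_k$ form a probability distribution on the arrows, with equal marginals. By cyclic symmetry, each type has total weight $1/n$. The inequality of arithmetic and geometric means gives
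$$\Big(\sum_Il_Ir_I\log X_I\Big)'=t\sum_{I'\to I}l_Ir_{I'}\beta_i\frac{X_{I'}/r_{I'}}{X_I/r_I}\ge t\gamma_k(\beta_1\cdots\beta_n)^{1/n}.$$
Integrate from a small $x_0>0$, where $W_{I,G_k}(x_0,z)\ge W_{I,G_k}(x_0,0)>0$. Since $x_0$ is arbitrary,
$$\sum_I l_Ir_I\log X_I(x)\ge t\gamma_k\tau(x)-o(t).$$
Each $\log X_I$ obeys the upper bound, so each obeys the matching lower bound. ∎

**Proposition 6.** *As $\rho\to\infty$,*
$$\rho^{-1/n}\log a_k(\rho z)\to\tau(x)\Lambda_k(z),\qquad\rho^{-1/n}\log\psi_j(x,\rho z)\to\tau(x)\kappa_j(z).$$
*The convergence is locally uniform in $\mathbb C_+$. The boundary values converge in measure on compact subsets of $\mathbb R\setminus\{0\}$.*

**Proof.** Write $\tau=\tau(x)$. The function $\log s_k$ has bounded imaginary part. Hence $\log s_k(\rho\,\cdot)-\log|s_k(i\rho)|$ is bounded locally in $\mathbb C_+$ and in $L^2(dt/(1+t^2))$ on the boundary. Also $\log|s_k(i\rho)|=O(\log\rho)$. So it suffices to treat the $a_k$.

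Proposition 4(iii), Lemma 5 and (2.2) give, for $1\le j\le n$,
$$\log|a_j|-\tau\operatorname{Re}\Lambda_j\le\log|a_{j-1}|-\tau\operatorname{Re}\Lambda_{j-1}+o(|z|^{1/n})\quad\text{on }R_j. \tag{3.1}$$

We claim that $\log|a_k|\le\tau\operatorname{Re}\Lambda_k+o(|z|^{1/n})$ in the whole plane. For $k=1$ this is Lemma 5, since $a_1$ is a multiple of $\phi_1$. For $2\le k<n$ we have $n\ge3$, and by induction and (3.1) the function $a_ke^{-(\tau+\eta)\Lambda_k}$ is bounded on both sides of $R_k$. Its order is at most $1/n<1/2$, so it is bounded by the Phragmén–Lindelöf theorem. This proves the claim.

By Helly's theorem, every sequence $\rho\to\infty$ has a subsequence along which all the functions $\rho^{-1/n}N_k(\rho t)\le Ct^{1/n}$ converge almost everywhere. By (2.7), $\rho^{-1/n}\log a_k(\rho z)$ then converges off $\overline{R_k}$ to an analytic function $A_k$. The boundary values converge in $L^2_{\rm loc}(\mathbb R\setminus\{0\})$, since the Hilbert transform is bounded on $L^2$.

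The function $H_k=\operatorname{Re}(A_k-\tau\Lambda_k)$ is nonpositive and harmonic off $\overline{R_k}$, and $H_n=0$. If $H_{k+1}=0$, then (3.1) gives $H_k\ge0$ almost everywhere on $R_{k+1}$. This ray lies inside the domain of $H_k$, so $H_k=0$ by the maximum principle. Since $A_k$ and $\Lambda_k$ are real on $R_{k+1}$, we conclude that $A_k=\tau\Lambda_k$ for every $k$. ∎

## 4. The coupling across one ray

In this section $S$ and $\tilde S$ are strings whose Weyl matrices satisfy
$$M_{k,k+1}=\tilde M_{k,k+1}\qquad(1\le k<n). \tag{4.1}$$
Fix interior points $x,\tilde x$ and a real number $c$. Put
$$g_j(z)=\log\psi_j(x,z)-\log\tilde\psi_j(\tilde x,z)-c .$$

Fix $k$ and use the variable $\lambda=-\varepsilon_kz$, so that $R_k$ becomes $(0,\infty)$. Let $\Omega=\mathbb C\setminus(-\infty,0]$. Write
$$u=g_k,\qquad v=g_{k+1},\qquad s=s_k,\qquad\tilde s=\tilde s_k.$$
Both $s$ and $\tilde s$ are Herglotz in $\lambda$. Let $\alpha(t),\tilde\alpha(t)\in[0,\pi]$ be the arguments of their boundary values.

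Let $U$ be the product of those of $u,v$ that do not vanish identically. We regard $\log|U|$ as a function on the plane, symmetric under conjugation. The principal argument is denoted by $\operatorname{Arg}$.

**Lemma 7.** *The function $\log|U|$ is locally integrable in $\Omega$. There is a measurable $\xi:(0,\infty)\to[-1,1]$ such that*
$$\frac1{2\pi}\Delta\log|U|+\xi'\ge0\quad\text{in }\mathcal D'(\Omega), \tag{4.2}$$
*where $\xi'$ is the distribution $\varphi\mapsto-\int_0^\infty\xi(t)\,\partial_t\varphi(t)\,dt$. Moreover, almost everywhere:*

*(a) $\pi\xi\ge-\alpha-\tilde\alpha$ near $0$;*

*(b) $\xi\le0$ if $u\equiv0$ or $v\equiv0$;*

*(c) $\pi|\xi|\le|\operatorname{Arg}(uv)|$ if neither vanishes identically.*

**Proof.** Put
$$f=\psi_k,\quad h=\psi_{k+1},\quad\tilde f=e^c\tilde\psi_k,\quad\tilde h=e^c\tilde\psi_{k+1},\quad\mu=M_{k,k+1}.$$
By Proposition 4, $\mu$ is Herglotz and
$$h=E+\mu f,\qquad\tilde h=\tilde E+\mu\tilde f,\qquad s=pfh,\qquad\tilde s=\tilde p\tilde f\tilde h. \tag{4.3}$$
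The functions $f,E,p$ and their counterparts are analytic in $\Omega$ and real on $(0,\infty)$. Both $p=a_{k-1}/(s_{k-1}a_{k+1})$ and $\tilde p$ are zero-free in $\Omega$ and positive on $(0,\infty)$. Our choice of branches gives
$$u+v=\log(s/p)-\log(\tilde s/\tilde p). \tag{4.4}$$
On $(0,\infty)$, away from the zeros of $f\tilde f$, we have $\operatorname{Im}u\in\pi\mathbb Z$, and $\operatorname{Im}u=0$ near $0$.

Both $u$ and $v$ have bounded imaginary part on small upper half-discs centred on $(0,\infty)$. We use the following standard fact.

$(*)$ Suppose that analytic functions $F_\eta$ on such a half-disc satisfy $|\operatorname{Im}F_\eta|\le C$ and converge locally uniformly to $F\not\equiv0$. Then $\log|F_\eta|\to\log|F|$ in $L^1$ of area, up to any compact part of the open diameter.

Indeed, $F_\eta$ is the quotient of the uniformly bounded functions $F_\eta/(F_\eta+i(C+1))$ and $1/(F_\eta+i(C+1))$. Map conformally to the unit disc, sending a point where $F\ne0$ to the centre. Jensen's inequality bounds the means of $\big|\log|F_\eta|\big|$ on concentric circles uniformly. So a boundary layer of width $\delta$ contributes $O(\delta)$, which proves $(*)$. In particular, $\log|U|$ is locally integrable.

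*Case 1: $s$ or $\tilde s$ is constant.* Suppose that $s$ is. At a zero $t>0$ of $f$, (4.3) and $|\mu(t+iy)|\le C/y$ would give $s(t+iy)\to0$. So $f$ has no zeros on $(0,\infty)$, and by (4.3) $\mu$ is analytic there.

Then $\tilde s$ is analytic there too. Its measure has no atom at $0$, so $\tilde s$ is constant, and $\tilde f$ has no zeros either. Thus $u$ and $v$ are analytic in $\Omega$, and we take $\xi=0$.

*Case 2: $u\equiv0$ or $v\equiv0$.* If both vanish, take $\xi=0$. Otherwise $U=u+v$. Put $X=fh$ and $Y=\tilde f\tilde h$. The difference $X-Y$ equals $f(E-\tilde E)$ if $u\equiv0$, and $f\tilde E-\tilde fE$ if $v\equiv0$. In both cases it is analytic in $\Omega$. By (4.4),
$$X-Y=UG,\qquad G=\sqrt{XY}\;\frac{\sinh(U/2)}{U/2}.$$

Near any compact part of $(0,\infty)$ we have $|\operatorname{Im}U|<3\pi/2$. So $\log G$ is analytic in the upper part of this neighbourhood, with bounded imaginary part. By reflection it differs from the Cauchy integral of $\pi^{-1}\arg G$ by a function that is analytic across the axis and real on it. Hence $\frac1{2\pi}\Delta\log|G|=-\frac1\pi(\arg G)'$ there. Since $\log|X-Y|$ is subharmonic, (4.2) holds with $\xi=-\pi^{-1}\arg G$.

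On the boundary, $G=\int_0^1X^\theta Y^{1-\theta}d\theta$ has argument between $\alpha$ and $\tilde\alpha$. This gives $-1\le\xi\le0$ and (a).

*Case 3: the remaining case.* We regularize $\mu$. For $\eta>0$ put
$$\mu_\eta(\lambda)=\mu(\lambda+i\eta),\qquad h_\eta=E+\mu_\eta f,\qquad s_\eta=pfh_\eta,$$
and define $\tilde h_\eta,\tilde s_\eta$ likewise. The measure $\sigma$ of $\mu$ is nonzero, so $\operatorname{Im}\mu_\eta>0$ on the real axis.

**The regularization is locally Herglotz.** Fix a compact set $\mathcal K\subset\Omega\cap\overline{\mathbb C_+}$. We claim that there is $c_0>0$ such that, for small $\eta$,
$$\operatorname{Im}s_\eta(\lambda)\ge c_0\operatorname{Im}\lambda\quad\text{on }\mathcal K. \tag{4.5}$$

On $(0,\infty)$ the measure of $s$ is $pf^2\sigma$. It is nonzero because $s$ is not constant. Choose a cutoff $0\le\chi\le1$ in $C_c(0,\infty)$ that equals $1$ near $\mathcal K\cap\mathbb R$ and has $\int\chi pf^2d\sigma>0$. With $d\sigma_\eta=\pi^{-1}\operatorname{Im}\mu_\eta(t)\,dt$, write
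$$\mu_\eta(\lambda)=r_\eta(\lambda)+\int\frac{\chi\,d\sigma_\eta}{t-\lambda},\qquad
s_\eta(\lambda)=A_\eta(\lambda)+\int\frac{\chi pf^2\,d\sigma_\eta}{t-\lambda}.$$
The functions $r_\eta$ are Herglotz and continue by reflection across the real axis near $\mathcal K$. Since $\sigma_\eta\to\sigma$ vaguely, they converge uniformly near $\mathcal K$. The same is then true of
$$A_\eta=pfE+pf^2r_\eta+\int\frac{(pf^2)(\lambda)-(pf^2)(t)}{t-\lambda}\,\chi\,d\sigma_\eta,$$
which is real on the real axis. The limit of $A_\eta$ is Herglotz, being $s$ with part of its measure removed. Hence $\operatorname{Im}A_\eta\ge-o(1)\operatorname{Im}\lambda$ on $\mathcal K$. The remaining integral in $s_\eta$ has imaginary part at least a fixed positive multiple of $\operatorname{Im}\lambda$. This proves (4.5), and the same argument applies to $\tilde s_\eta$.

From now on $\mathcal K$ is a rectangle based on $(0,\infty)$. By (4.5), $s_\eta$ has no nonreal zeros in $\mathcal K$, and its real zeros are simple. So the zeros of $f$ are simple, and $h_\eta\neq0$ at them. At the other real points $\operatorname{Im}h_\eta\ne0$. Thus $h_\eta$ and $\tilde h_\eta$ are zero-free on $\mathcal K$.

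Define $v_\eta$ by (4.4), with $s_\eta,\tilde s_\eta$ in place of $s,\tilde s$. It is a branch of $\log(h_\eta/\tilde h_\eta)$, analytic up to the real axis, and $v_\eta\to v$. Put $U_\eta=uv_\eta$.

**The boundary values of $U_\eta$ avoid the negative axis.** Take a real point where $f\tilde f\ne0$, and let $\alpha_\eta,\tilde\alpha_\eta\in(0,\pi)$ be the arguments of $s_\eta,\tilde s_\eta$. Then
$$|h_\eta|\sin\alpha_\eta=|f|\operatorname{Im}\mu_\eta,\qquad|\tilde h_\eta|\sin\tilde\alpha_\eta=|\tilde f|\operatorname{Im}\mu_\eta .$$
The same function $\mu_\eta$ occurs in both identities. Dividing them gives $\operatorname{Re}v_\eta$, and (4.4) gives $\operatorname{Im}v_\eta$. The result is
$$v_\eta=\bar u+\int_{\alpha_\eta}^{\tilde\alpha_\eta}\frac{e^{-i\beta}}{\sin\beta}\,d\beta. \tag{4.6}$$

If $\operatorname{Im}u\ne0$, then $|\operatorname{Im}u|\ge\pi>|\tilde\alpha_\eta-\alpha_\eta|$. So $u$ and $\overline{v_\eta}$ lie in the same open half-plane, and $U_\eta\notin(-\infty,0]$.

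If $u$ is real, multiply (4.6) by $u$. When $u(\tilde\alpha_\eta-\alpha_\eta)<0$ we get $\operatorname{Im}U_\eta>0$. Otherwise $U_\eta$ lies in the convex sector $-\max(\alpha_\eta,\tilde\alpha_\eta)\le\arg\le0$. Again $U_\eta$ is not negative, and
$$\operatorname{Arg}U_\eta\ge-\max(\alpha_\eta,\tilde\alpha_\eta)\quad\text{where }\operatorname{Im}u=0\text{ and }U_\eta\ne0. \tag{4.7}$$

**The exceptional points.** Put $\xi_\eta=\pi^{-1}\operatorname{Arg}U_\eta$. This function is smooth except at the finitely many real zeros of $f\tilde f$ and of $U_\eta$ in $\mathcal K$. Away from these points, the Cauchy–Riemann equations show that $\frac1{2\pi}\Delta\log|U_\eta|+\xi_\eta'$ has no mass on the real axis. Let $t_0$ be an exceptional point and let $d\in[-2,2]$ be the jump of $\xi_\eta$ there.

Suppose that exactly one of $f,\tilde f$ vanishes at $t_0$. Then $u=\pm\log(\lambda-t_0)$ plus an analytic function. So $|\nabla\log|u||=o(1/|\lambda-t_0|)$, and the Laplacian has no atom at $t_0$. Exactly one of $h_\eta(t_0),\tilde h_\eta(t_0)$ is real, so $v_\eta(t_0)\notin\mathbb R$. Hence $U_\eta/|U_\eta|$ has the same nonreal limit from both sides, and $d=0$.

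In every other case $U_\eta$ continues analytically to $t_0$, with a zero of some order $q\ge0$. The atom at $t_0$ is $q+d$, which is an even integer. It can be negative only if $q=0$ and $d=-2$. Then $f(t_0)=\tilde f(t_0)=0$, $U_\eta(t_0)<0$ and $\xi_\eta(t_0+)=-1$.

This is impossible. The derivative $s_\eta'(t_0)=(pf'E)(t_0)$ is real, and it is positive by (4.5). The same holds for $\tilde s_\eta$, so $\alpha_\eta,\tilde\alpha_\eta\to0$ as $t\downarrow t_0$. If $\operatorname{Im}u(t_0)\ne0$, then (4.6) puts $u(t_0)$ and $\overline{v_\eta(t_0)}$ in the same open half-plane, contradicting $U_\eta(t_0)<0$. If $\operatorname{Im}u(t_0)=0$, then (4.7) gives $\xi_\eta(t_0+)\ge0$.

Thus (4.2) holds for $U_\eta$ and $\xi_\eta$ in the interior of the union of $\mathcal K$ and its reflection.

**Removing the regularization.** By $(*)$, $\log|U_\eta|\to\log|U|$ locally in $L^1$. Exhaust $(0,\infty)$ by bases of rectangles, and let $\xi$ be a weak-$*$ limit of $\xi_\eta$ along a diagonal sequence. This gives (4.2).

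For almost every $t$ we have $\mu(t+i\eta)\to\mu(t+i0)$, and the boundary values of $s,\tilde s,U$ are nonzero. At such $t$, $\alpha_\eta\to\alpha$, $\tilde\alpha_\eta\to\tilde\alpha$ and $U_\eta\to U$. This gives (c), and (4.7) gives (a). ∎

## 5. A monotonicity formula

Keep assumption (4.1) and the functions $g_j$. Let $\xi_k$ be the function supplied by Lemma 7 for the ray $R_k$. Let $\ell$ be the number of $j$ with $g_j\not\equiv0$, and define
$$V(r)=\frac1{2\pi}\int_0^{2\pi}\sum_{g_j\not\equiv0}\log|g_j(re^{i\theta})|\,d\theta,\qquad
\Theta(r)=rV'(r)+\sum_{k=1}^{n-1}\xi_k(r).$$
We identify functions of $r$ that agree almost everywhere.

**Lemma 8.** *The function $\Theta$ is nondecreasing. It jumps by at least $2$ at the modulus of any nonreal zero of a function $g_j\not\equiv0$. Furthermore:*

*(i) If $V(r)\le a\log r+O(1)$ as $r\to0$, then $\Theta\ge a$. In particular, $\Theta\ge0$.*

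*(ii) If $\tau(x)\ne\tilde\tau(\tilde x)$, then $\ell=n$ and $\Theta\le1$.*

**Proof.** Consider either open half-axis. The indices $1,\dots,n$ split into the pairs $(k,k+1)$ for which $R_k$ is that half-axis, and possibly the single indices $1$ and $n$. By (2.2), an unpaired $g_1$ or $g_n$ is analytic across the half-axis.

Adding the inequalities (4.2), we find that
$$\frac1{2\pi}\Delta\sum_{g_j\not\equiv0}\log|g_j|+\sum_k\xi_k'$$
is a positive measure on $\mathbb C\setminus\{0\}$. Here $\xi_k'$ is carried by $R_k$, with the derivative taken away from the origin. Off the real axis this measure counts the zeros, which come in conjugate pairs. Testing with radial functions shows that its image under $z\mapsto|z|$ is $\Theta'$. This proves the first two assertions.

(i) Since $s_k$ has a finite limit at $0$, the Herglotz representation of $\log s_k$ gives $\int_0^1\alpha(t)\,dt/t<\infty$. The same holds for $\tilde\alpha$. By Lemma 7(a), for $0<r<r_0$,
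$$V(r_0)-V(r)=\int_r^{r_0}\Big(\Theta-\sum_k\xi_k\Big)\frac{dt}t\le\Theta(r_0)\log\frac{r_0}r+O(1).$$
Letting $r\to0$ gives $\Theta(r_0)\ge a$. By (2.8), the value $a=0$ is always allowed.

(ii) Put $d=\tau(x)-\tilde\tau(\tilde x)\neq0$. By Proposition 6, $\rho^{-1/n}g_j(\rho z)\to d\,\kappa_j(z)$, so $\ell=n$. On $R_k$, the rescaled product $g_kg_{k+1}$ converges locally in measure to $d^2|\kappa_k|^2>0$. Lemma 7(c) then gives $\int_\rho^{2\rho}|\xi_k|\,dt/t\to0$. Hence, for every $r_0$,
$$V(r)\ge(\Theta(r_0)-o(1))\log r\qquad(r\to\infty).$$
But $V(r)\le\log r+O(1)$ by (2.8). ∎

**Proposition 9 (rigidity).** *Assume (4.1). Suppose that, for all $j$ and all small $r$,*
$$|\psi_j(x,re^{i\theta})-\tilde\psi_j(\tilde x,re^{i\theta})|\le Cr/|\sin\theta|. \tag{5.1}$$
*Then $\psi_j(x,\cdot)=\tilde\psi_j(\tilde x,\cdot)$ for all $j$.*

**Proof.** Take $c=0$, and suppose that $\ell\ge1$. By (5.1) and (2.8), $|e^{g_j}-1|\le C_1r/\sin^2\theta$. Also $g_j(ir)\to0$ as $r\to0$, since the limit is real.

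In the region $C_1r<\frac12\sin^2\theta$, $g_j$ is therefore the principal logarithm of $e^{g_j}$, and $|g_j|\le2C_1r/\sin^2\theta$. Outside this region (2.8) applies. In both cases $|g_j|\le Cr/|\sin\theta|^3$ for small $r$. Hence $V(r)\le\ell\log r+O(1)$ as $r\to0$, and Lemma 8(i) gives
$$\Theta\ge\ell .$$
If $\tau(x)\ne\tilde\tau(\tilde x)$, this contradicts Lemma 8(ii), since $n\ge2$.

Suppose then that $\tau(x)=\tilde\tau(\tilde x)$. There are at most $\ell-1$ indices $k$ for which neither $g_k$ nor $g_{k+1}$ vanishes identically. For these $\xi_k\le1$, and for the others $\xi_k\le0$. Thus
$$rV'(r)\ge\ell-(\ell-1)=1,$$
so $V(r)\ge\log r-O(1)$ as $r\to\infty$.

On the other hand, $r^{-1/n}g_j(re^{i\theta})\to0$ by Proposition 6, and these functions are bounded by $C/|\sin\theta|$. Fatou's lemma gives $V(r)-\frac\ell n\log r\to-\infty$. This is a contradiction, because $\ell\le n$. ∎

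**Proposition 10 (ordering).** *Assume (4.1) and $\tau(x)\ne\tilde\tau(\tilde x)$. Then, throughout $\mathbb C_+$, the function*
$$\operatorname{Im}\big(\log\psi_j(x,z)-\log\tilde\psi_j(\tilde x,z)\big)$$
*has the sign of $(\tau(x)-\tilde\tau(\tilde x))\operatorname{Im}\kappa_j(z)$.*

**Proof.** For every real $c$, Lemma 8 gives $0\le\Theta\le1$. So $\Theta$ has no jump of size $2$, and $g_j$ has no zero in $\mathbb C_+$. Since $c$ is arbitrary, the displayed function never vanishes. Proposition 6 identifies its sign. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** (a) We may assume that $x,\tilde x>0$. We have
$$\psi_j(x,z)-\tilde\psi_j(\tilde x,z)=\sum_{i\le j}M_{ij}(z)\big(\phi_i(x,z)-\tilde\phi_i(\tilde x,z)\big).$$
The differences on the right are entire and vanish at $z=0$. For $i=n$ this holds because $\phi_n(\cdot,0)=\tilde\phi_n(\cdot,0)=1$. Proposition 4(i) gives (5.1), so the Weyl solutions agree by Proposition 9. Since $M$ is invertible, the $\phi_j$ agree too.

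(b) Suppose that the curve of $S$ is contained in that of $\tilde S$. The relation $w_1[0,x)=\tilde w_1[0,\tilde x)$ defines an increasing homeomorphism of $[0,b)$ onto an interval $[0,b')\subset[0,\tilde b)$. Identify the two intervals through this map. By (a), the first rows of $W$ and $\tilde W$ agree.

Suppose that the $i$th rows agree, where $i<n$. Then $w_i=\tilde w_i$, since $W_{i,i+1}(x,0)=w_i[0,x)$. By (1.1) the next rows agree $w_i$-almost everywhere, and hence everywhere by left-continuity. So $W=\tilde W$. Finally, $dW_{n1}=zW_{11}\,dm$ and $W_{11}(x,1)\ge1$ give $m=\tilde m$.

If $b'<\tilde b$, then $S$ is regular and $\tilde\psi_2(b',z)=\psi_2(b,z)=0$. This contradicts (2.2). Hence $b'=\tilde b$. ∎

**Proof of Theorem 2.** We first observe:

$(\dagger)$ For $0<x<b$ and $1\le k<n$, the function $\psi_{k+1}(x,\cdot)$ is not analytic across $R_k$.

Otherwise $s_k$ would be analytic there, and hence constant. Case 1 of Lemma 7 would then give $a_k=1$, contradicting Proposition 6 and $\tau(x)>0$.

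*Points of equal optical length.* Suppose that $0<x<b$ and $\tau(x)=\tilde\tau(\tilde x)$. Apply Proposition 10 to the pairs $(x',\tilde x)$ as $x'$ tends to $x$ from either side. The branch $\log\psi_j(x',z)$ is continuous in $x'$. Indeed, $\psi_j$ is jointly continuous and zero-free for $z\in\mathbb C_+$, and it has a positive limit as $z\to0$ along the imaginary axis, locally uniformly in $x'$.

The two one-sided limits give opposite inequalities. So $\log\psi_j(x,\cdot)-\log\tilde\psi_j(\tilde x,\cdot)$ is a real constant $c_j$. Now
$$E_k-e^{c_{k+1}}\tilde E_k=(e^{c_{k+1}-c_k}-1)\,M_{k,k+1}\psi_k$$
is analytic across $R_k$. By $(\dagger)$, $c_{k+1}=c_k$. Hence $\phi_j(x,z)=e^{c_1}\tilde\phi_j(\tilde x,z)$ for all $j$. Taking $j=n$ and $z=0$ gives $c_1=0$. We have proved that
$$\tau(x)=\tilde\tau(\tilde x)>0\quad\Longrightarrow\quad\Gamma(x)=\tilde\Gamma(\tilde x). \tag{6.1}$$

*The function $\tilde\tau$ is not identically zero.* If it were, Proposition 10 would give, for all $x$ and $\tilde x$,
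$$0\le\operatorname{Im}\log\tilde a_1(\tilde x,i)<\operatorname{Im}\log a_1(x,i).$$
By (1.1), $1\le a_1(x,1)\le W_{nn}(x,1)\to1$ as $x\to0$. Thus the sum of the reciprocal zeros of $a_1(x,\cdot)$ tends to $0$, and so does the right-hand side above.

Hence $\tilde a_1=1$ for every $\tilde x$. Then $\tilde\phi_1$ is independent of $z$, and $\tilde m$ vanishes on $(0,\tilde b)$. It follows that $M_{12}$ is a polynomial of degree at most one. So $\psi_2$ is entire, contrary to $(\dagger)$.

*Conclusion.* If $\sup\tilde\tau\ge\sup\tau$, then (6.1) shows that the curve of $S$ lies in that of $\tilde S$.

Otherwise, every $\tilde x$ with $\tilde\tau(\tilde x)>0$ has a partner $x$ as in (6.1), and $\tilde w_1[0,\tilde x)=w_1[0,x)$. As $\tilde\tau(\tilde x)\downarrow0$ we get $x\to0$, and therefore $\tilde x\to0$. So $\tilde\tau>0$ on $(0,\tilde b)$, and the curve of $\tilde S$ lies in that of $S$.

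In both cases Theorem 1(b) applies. ∎

**Proof of Theorem 3.** Suppose that $m$ and $\tilde m$ give the same functions $M_{k,k+1}$. The strings are regular, so by (2.4) their Weyl solutions are analytic at $z=0$. Their values at $z=0$ depend only on the $w_i$. Hence (5.1) holds with $\tilde x=x$, and Proposition 9 gives $\phi_1=\tilde\phi_1$.

As in the proof of Theorem 1, the last columns of $W$ and $\tilde W$ then agree. So $\phi_1(\cdot,1)\,m=\phi_1(\cdot,1)\,\tilde m$. Since $\phi_1(x,1)>0$ for $x>0$, we get $m=\tilde m$.

The two spectra with index $k$ are the zeros of $\Delta_k$ and $P_k$, taken at $L=b$. These entire functions have order at most $1/n<1$. Their values at $0$ are positive and depend only on the $w_i$. By Hadamard's theorem, the spectra determine both functions, and hence $M_{k,k+1}=-P_k/\Delta_k$.

Finally, let $w_j=w_{n-j}$ for all $j$. If $y$ and $\hat y$ solve (1.1) with parameters $z$ and $(-1)^nz$, then $\sum_i(-1)^iy_i\hat y_{n+1-i}$ is constant. Jacobi's formula for the minors of an inverse matrix gives
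$$\Delta_{n-k}(z)=\Delta_k((-1)^nz),\qquad P_{n-k}(z)=P_k((-1)^nz).$$
So the indices $k\le n/2$ suffice. ∎
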